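\documentclass[12pt,twoside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
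\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\title[Horocycle Potentials]{Positive Lyapunov Exponents and Anderson Localization for Horocycle Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Schr\"odinger operators on the line whose potential is an analytic function sampled along the horocycle flow of a closed hyperbolic surface, a uniquely ergodic flow of zero entropy. For every non-constant sampling function, and above an explicit energy that tends to zero with the coupling, we prove that the Lyapunov exponent is real analytic and positive outside a discrete set, and that Anderson localization holds almost surely. We also obtain a Furstenberg type positivity criterion for cocycles over this flow.
\end{abstract}

\maketitle

\section{Introduction and main statements}\label{intro}

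In~\cite{CDK}, A. Cai, P. Duarte and S. Klein extended Furstenberg's positivity theorem to random compositions of quasiperiodic cocycles. One of their applications concerns the potential
\begin{equation}\label{modulated}
v(\theta+\alpha_0+\cdots+\alpha_{n-1}),
\end{equation}
where $v$ is analytic and non-constant. If the frequencies $\alpha_n$ all equal one Diophantine number and $v$ is small, the Lyapunov exponent vanishes on the spectrum. If they are i.i.d. with a mildly non-degenerate law, it is positive however small $v$ may be. The authors of~\cite{CDK} point to Anderson localization as the expected consequence.

The purpose of this paper is to find out whether this behavior needs any randomness at all. {\em Can an analytic dynamical system of zero entropy produce positive Lyapunov exponents and localization at arbitrarily weak coupling?}

The best known test case is the skew-shift, which is~\eqref{modulated} with $\alpha_n=\alpha_0+n\beta$. Positivity is conjectured there for all couplings. It is known at large coupling~\cite{BGS}, while at small coupling the results are partial, see~\cite{Bourgain,Kruger,HLS}. To our knowledge, the ergodic potentials known to be localized at all small couplings have either positive entropy, as in~\cite{BS,ADZ,GK}, or a singular sampling function, as in~\cite{JK}. Analytic quasiperiodic potentials with Diophantine frequencies behave in the opposite way: at weak coupling, or at high energy, their spectrum is purely absolutely continuous~\cite{Eliasson}.

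We answer the question affirmatively, in continuous time, for the other classical parabolic system, the horocycle flow. The answer holds for every non-constant analytic sampling function. We begin by describing the model.

\subsection*{The base dynamics}
Let $G=\SL_2(\R)$ and let $M=\Gamma\backslash G$ be the unit tangent bundle of a closed oriented hyperbolic surface, with its Haar probability measure $m$. The matrices
$$U=\begin{bmatrix}0&1\\0&0\end{bmatrix},\qquad X=\begin{bmatrix}1/2&0\\0&-1/2\end{bmatrix},\qquad Y=\begin{bmatrix}0&0\\1&0\end{bmatrix}$$
are also regarded as vector fields on $M$. Put $n_t=e^{tU}$, $a_s=e^{sX}$ and $\bar n_r=e^{rY}$. The horocycle flow $x\mapsto xn_t$, the geodesic flow $x\mapsto xa_s$ and the flow $x\mapsto x\bar n_r$ preserve $m$, and
\begin{equation}\label{commutation}
a_s\,n_t=n_{e^st}\,a_s,\qquad n_{-t}\,Y\,n_t=Y-2tX-t^2U .
\end{equation}
The horocycle flow is minimal, mixing and uniquely ergodic~\cite{Fur}. Its orbits separate at most quadratically, so its entropy is zero.

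\subsection*{The fiber dynamics}
A function $Q\in C^0(M,\C)$ determines the equations
\begin{equation}\label{ode}
u''(t)+Q(xn_t)\,u(t)=0,\qquad x\in M .
\end{equation}
Let $A^t(x)\in\SL_2(\C)$ be the matrix taking $(u'(0),u(0))$ to $(u'(t),u(t))$. This is a linear cocycle over the horocycle flow, which we identify with $Q$. It acts on the slopes $u'/u$ by M\"obius maps. Its Lyapunov exponent is
$$L(Q):=\lim_{t\to\infty}\frac1t\int_M\log\norm{A^t(x)}\,dm(x).$$

\begin{definition}
Let $Q\colon M\to\R$ be real analytic. We call $Q$ {\em monotone} if $2Q-XQ>0$ on $M$. As in~\cite{CDK}, we call $Q$ {\em non-compact} if there is no measurable $B\colon M\to\SL_2(\R)$ such that, for each $t$, we have $B(xn_t)^{-1}A^t(x)B(x)\in\SO_2(\R)$ for $m$-a.e. $x$.
\end{definition}

\subsection*{The Schr\"odinger cocycle}
Given a real analytic $f\colon M\to\R$, consider the operators on $L^2(\R)$
\begin{equation}\label{op}
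H(x)=-\frac{d^2}{dt^2}+f(xn_t).
\end{equation}
Their eigenvalue equation is~\eqref{ode} with $Q=E-f$. We write $L(E)$ for its Lyapunov exponent and $N(E)$ for the integrated density of states. The cocycle $E-f$ is monotone exactly when
$$E>E_0:=\max_M\big(f-\tfrac12Xf\big).$$
If $f$ is replaced by $\lambda f$ with $\lambda>0$, the threshold becomes $\lambda E_0$.

\subsection*{The main statements}
Our main result is the following.

\begin{theorem}\label{main}
Let $f\colon M\to\R$ be real analytic and non-constant.
\begin{enumerate}
\item The functions $L$ and $N$ are real analytic on $(E_0,\infty)$, and this half-line is contained in the spectrum of every $H(x)$.
\item $L(E)>0$ on $(E_0,\infty)$, except possibly at isolated points.
\item For $m$-a.e. $x$, the spectrum of $H(x)$ in $(E_0,\infty)$ is pure point, and every eigenfunction $\psi$ with eigenvalue $E>E_0$ satisfies
\begin{equation}\label{decay}
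\limsup_{|t|\to\infty}\frac1{|t|}\log\abs{\psi(t)}\le -L(E)<0 .
\end{equation}
\end{enumerate}
\end{theorem}

Dynamical localization also holds away from the zeros of $L$, see Theorem~\ref{localization}. Isolated zeros can occur, see Example~\ref{zeros}. For comparison with item (1), the regularity in the energy obtained for the mixed random-quasiperiodic models is H\"older continuity~\cite{CDK2}.

At weak coupling the exponent obeys the formula familiar from random potentials, see~\cite{PF}. Let $\sigma_f$ be the spectral measure of $f$, defined by $\int f(xn_t)f(x)\,dm(x)=\int e^{-i\omega t}\,d\sigma_f(\omega)$.

\begin{theorem}\label{weak}
Let $f\not\equiv0$ be real analytic with zero mean. On $(0,\infty)$ the measure $\sigma_f$ has a real analytic density $S_f\not\equiv0$, and
$$L(E-\lambda f)=\frac{\pi\lambda^2}{4E}\,S_f(2\sqrt E)+O(|\lambda|^3)\qquad\text{as }\lambda\to0,$$
locally uniformly in $E>0$.
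\end{theorem}

For the operator of a vibrating string there is no threshold, and we obtain localization on the whole spectrum.

\begin{theorem}\label{string}
Let $g\not\equiv0$ be real analytic with zero mean, and let $\rho=1+\lambda g$. For every small enough $\lambda\ne0$ and $m$-a.e. $x$, the operator $-\rho(xn_t)^{-1}d^2/dt^2$ on $L^2(\R,\rho(xn_t)\,dt)$ has an orthonormal basis of exponentially decaying eigenfunctions.
\end{theorem}

We also prove a counterpart of the positivity criterion~\cite[Theorem 1.1]{CDK}, with monotonicity in the place of independence and irreducibility.

\begin{theorem}\label{criterion}
A monotone cocycle $Q$ has $L(Q)>0$ if and only if it is non-compact. Moreover, $L$ is real analytic on the open cone of monotone elements of any finite dimensional space of analytic functions.
\end{theorem}

Each relation in~\eqref{commutation} has its own role in the proofs. By the first, moving $x$ along a geodesic dilates the potential. An imaginary dilation makes a monotone cocycle uniformly hyperbolic, and it changes the Floquet exponent by an explicit factor. By the second, moving $x$ along $Y$ acts like a constant electric field, which destroys resonances between distant intervals. To reach every coupling we show that if $L$ vanished on a half-line, then $f$ would extend meromorphically to $\SL_2(\C)$.

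The first step combines the dilation analyticity of J. Aguilar and J. M. Combes~\cite{AC} with the approach of A. Avila and R. Krikorian to monotonic quasiperiodic cocycles~\cite{AK}, which is the earlier work closest in method. The first relation in~\eqref{commutation} was used by R. Tiedra de Aldecoa~\cite{Tiedra} to produce positive commutators for time changes of the flow. The elimination of resonances follows the scheme of J. Bourgain and M. Goldstein~\cite{BG}, with $Y$ in the role of the frequency.

\begin{remark}
We prove nothing about~\eqref{op} at energies $E\le E_0$. The method needs continuous time, since a lattice cannot be dilated. In particular it does not settle the skew-shift conjecture.
\end{remark}

\section{Dissipative cocycles}\label{dissipative}

This section collects the Weyl theory that we need. Let $\HH$ be the upper half-plane, $\overline\HH$ its closure in the Riemann sphere, and
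$$\Dcal:=\{Q\in C^0(M,\C)\colon \im Q>0\}.$$
Every solution of~\eqref{ode} satisfies
\begin{equation}\label{flux}
\frac{d}{dt}\im(u'\bar u)=-\im Q(xn_t)\,|u|^2 .
\end{equation}

\begin{proposition}\label{weyl}
For $Q\in\Dcal$ and $x\in M$ there is a unique solution $u_x$ of~\eqref{ode} with $u_x(0)=1$ and $\im(u_x'\bar u_x)>0$ on $\R$. Its slope $\mu_Q(x):=u_x'(0)\in\HH$ is continuous in $x$, and $Q\mapsto\mu_Q\in C^0(M,\C)$ is holomorphic. Moreover,
\begin{gather}
u_x'(t)=\mu_Q(xn_t)\,u_x(t),\qquad U\mu_Q+\mu_Q^2+Q=0,\label{riccati}\\
\int_t^\infty\im Q(xn_\tau)\,|u_x(\tau)|^2\,d\tau=\im\mu_Q(xn_t)\,|u_x(t)|^2 .\label{tail}
\end{gather}
\end{proposition}

\begin{proof}
By~\eqref{flux}, the M\"obius map $A^1(x)^{-1}$ sends $\overline\HH$ into $\HH$. The image lies in a fixed compact subset of $\HH$, for all $x\in M$ and all cocycles near a given $Q$. Hence these maps contract the Poincar\'e metric uniformly. The nested discs $A^j(x)^{-1}\overline\HH$ therefore shrink to a point $\mu_Q(x)$, uniformly in $x$ and locally uniformly in $Q$. This gives continuity and holomorphy.

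For a non-zero solution, $\im(u'\bar u)$ is strictly decreasing. It is thus positive on $\R$ exactly when the initial slope lies in all these discs. This proves existence and uniqueness. Uniqueness, applied to the translates of $u_x$, gives~\eqref{riccati}. By~\eqref{flux}, $u_x\in L^2(0,\infty)$. So the decreasing function $\im(u_x'\bar u_x)=\im\mu_Q(xn_t)|u_x|^2$ tends to $0$, and~\eqref{tail} follows.
\end{proof}

The Floquet exponent is the holomorphic function
$$w\colon\Dcal\to\HH,\qquad w(Q):=\int_M\mu_Q\,dm .$$

\begin{proposition}\label{exponent}
For $Q\in\Dcal$,
$$L(Q)=-\re w(Q)=\frac12\int_M\frac{\im Q}{\im\mu_Q}\,dm .$$
\end{proposition}

\begin{proof}
The imaginary part of the Riccati equation in~\eqref{riccati} reads
$$U\log\im\mu_Q+2\re\mu_Q+\im Q/\im\mu_Q=0 .$$
Integrating it gives the second equality, and shows that $\re w(Q)<0$. By~\eqref{riccati} and the ergodic theorem, $(u_x',u_x)$ has exponential growth rate $\re w(Q)$. By the Oseledets theorem this rate is $\pm L(Q)$, so it is $-L(Q)$.
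\end{proof}

The geodesic flow acts on cocycles by
$$Q^s(x):=e^{-2s}\,Q(xa_s),\qquad s\in\R .$$

\begin{proposition}\label{scaling}
For $Q\in\Dcal$ and $s\in\R$ we have $\mu_{Q^s}(x)=e^{-s}\mu_Q(xa_s)$ and $w(Q^s)=e^{-s}w(Q)$.
\end{proposition}

\begin{proof}
By~\eqref{commutation}, if $u$ solves the equation of $Q$ at the point $xa_s$, then $t\mapsto u(e^{-s}t)$ solves the equation of $Q^s$ at the point $x$. The first identity follows from uniqueness in Proposition~\ref{weyl}. The second follows from the invariance of $m$ under the geodesic flow.
\end{proof}

\section{Monotone cocycles}\label{monotone}

In this section we continue Proposition~\ref{scaling} to complex $s$ and prove Theorem~\ref{criterion}.

\subsection*{A formula for the Lyapunov exponent}
Let $\Vcal$ be a finite dimensional space of real analytic functions $M\to\R$, and let $\Vcal_\C$ be its complexification. We may assume that $\Vcal$ contains the constants. Since $M$ is compact, for $Q\in\Vcal_\C$ the map $s\mapsto Q^s\in C^0(M,\C)$ extends holomorphically to a horizontal strip around $\R$ that depends only on $\Vcal$. The extension is linear in $Q$, and $(Q^s)^\sigma=Q^{s+\sigma}$ for real $\sigma$.

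\begin{theorem}\label{formula}
Let $Q_0\in\Vcal$ be monotone. There are $c,\theta_0>0$ and a ball $\Bcal\subset\Vcal_\C$ centered at $Q_0$ with the following properties.
\begin{enumerate}
\item $\im Q^{-i\theta}\ge\im Q+c\,\theta$ for $Q\in\Bcal$ and $0\le\theta\le\theta_0$.
\item The function $\tilde w(Q):=e^{-i\theta_0}w(Q^{-i\theta_0})$ is holomorphic on $\Bcal$, and it agrees with $w$ on $\Bcal\cap\Dcal$.
\item For real $Q\in\Bcal$ and $0<\theta\le\theta_0$,
$$\tilde w(Q)=e^{-i\theta}w(Q^{-i\theta})\qquad\text{and}\qquad L(Q)=-\re\tilde w(Q).$$
\end{enumerate}
\end{theorem}

\begin{proof}
Uniformly for $Q$ in a bounded subset of $\Vcal_\C$,
$$Q^{-i\theta}=Q+i\theta\,(2Q-XQ)+O(\theta^2).$$
Near $Q_0$ the real part of $2Q-XQ$ has a positive lower bound, which proves (1). Shrink $\Bcal$ so that $\abs{\im Q}<c\,\theta_0$ on it. Then $Q^{-i\theta_0}\in\Dcal$ for all $Q\in\Bcal$, so $\tilde w$ is defined and holomorphic.

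Fix $Q\in\Bcal$. The set of $s$ with $Q^s\in\Dcal$ is open and invariant under real translations. On this set $e^sw(Q^s)$ is holomorphic. By Proposition~\ref{scaling} it is also invariant under real translations, hence locally constant. By (1), the set contains $-i\theta$ for $0\le\theta\le\theta_0$ if $Q\in\Dcal$, and for $0<\theta\le\theta_0$ if $Q$ is real. This proves (2) and the first identity in (3).

Let $Q\in\Bcal$ be real. The function $z\mapsto L(Q+z)$ is subharmonic and invariant under complex conjugation. For small $z\in\HH$ it equals $-\re\tilde w(Q+z)$, by (2) and Proposition~\ref{exponent}. Its value at $0$ is the limit of its averages over small discs, and this limit is $-\re\tilde w(Q)$.
\end{proof}

\subsection*{The positivity criterion}
The argument below is that of S. Kotani~\cite{Kotani}, with the dilation parameter in the place of the energy; compare~\cite{AK}.

\begin{proof}[Proof of Theorem~\ref{criterion}]
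Analyticity follows from Theorem~\ref{formula}. Suppose that $Q$ is conjugate to rotations by a measurable $B$. Almost every orbit returns infinitely often to a set where $B$ is bounded, so $L(Q)=0$.

Conversely, let $L(Q)=0$. Then $\tilde w(Q)$ is purely imaginary, and
$$L(Q^{-i\theta})=-\re\big(e^{i\theta}\tilde w(Q)\big)=O(\theta).$$
Write $\mu_\theta:=\mu_{Q^{-i\theta}}$. Since $\im Q^{-i\theta}\ge c\,\theta$, Proposition~\ref{exponent} gives
\begin{equation}\label{kotani bound}
\sup_{0<\theta\le\theta_0}\int_M\frac{dm}{\im\mu_\theta}<\infty .
\end{equation}
For each $x$, the function $s\mapsto\mu_{Q^s}(x)$ maps the strip $-\theta_0<\im s<0$ holomorphically into $\HH$. Hence it has a finite vertical limit at almost every real $\sigma$. Since $\mu_{Q^{\sigma-i\theta}}(x)=e^{-\sigma}\mu_\theta(xa_\sigma)$, Fubini's theorem shows that $\mu(x):=\lim_{\theta\downarrow0}\mu_\theta(x)$ exists and is finite for $m$-a.e. $x$.

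By~\eqref{kotani bound} and Fatou's lemma, $\mu(x)\in\HH$ almost everywhere. Passing to the limit in~\eqref{riccati} gives $A^t(x)\cdot\mu(x)=\mu(xn_t)$. Any measurable $B\colon M\to\SL_2(\R)$ with $B(x)\cdot i=\mu(x)$ then conjugates the cocycle into $\SO_2(\R)$.
\end{proof}

\section{Applications to Schr\"odinger cocycles}\label{schrodinger}

We now take for $\Vcal$ the span of $1$ and $f$.

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Recall that $\pi N(E)=\lim_{\eta\downarrow0}\im w(E+i\eta-f)$, and that the almost sure spectrum is the support of $dN$, see~\cite{PF}. By minimality this is the spectrum of every $H(x)$. Theorem~\ref{formula} shows that $L$ and $N$ are analytic on $(E_0,\infty)$. Since $N$ is also non-decreasing and unbounded, it is strictly increasing there.
\end{proof}

\subsection*{Weak coupling}

\begin{proof}[Proof of Theorem~\ref{weak}]
Positive constants are monotone. So $\tilde w(E-\lambda f)$ is holomorphic in $(E,\lambda)$ near $(0,\infty)\times\{0\}$, and we may compute its Taylor coefficients $w_j(E)$ in $\lambda$ for $E\in\HH$.

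Write $E=k^2$ with $\re k,\im k>0$, and $\mu_{E-\lambda f}=ik+\lambda\mu_1+\lambda^2\mu_2+\cdots$. By~\eqref{riccati},
$$U\mu_1+2ik\mu_1=f,\qquad U\mu_2+2ik\mu_2=-\mu_1^2 .$$
The first equation has the unique bounded solution
$$\mu_1(x)=-\int_0^\infty e^{2ikt}f(xn_t)\,dt ,$$
so $w_1=0$. Let $C_f(t):=\int f(xn_t)f(x)\,dm(x)$. Integrating the second equation over $M$, we get
\begin{align*}
w_2(E)&=-\frac1{2ik}\int_0^\infty\!\!\int_0^\infty e^{2ik(t+\tau)}C_f(t-\tau)\,dt\,d\tau\\
&=-\frac1{4k^2}\int_0^\infty e^{2ikt}C_f(t)\,dt=-\frac1{4E}\int_\R\frac{i\,d\sigma_f(\omega)}{2k-\omega}.
\end{align*}
The real part of the last integral is $\pi$ times the Poisson integral of $\sigma_f$ at $2k$. Since $w_2$ continues analytically across $(0,\infty)$, the measure $\sigma_f$ has an analytic density $S_f$ there, and $-\re w_2(E)=\pi S_f(2\sqrt E)/(4E)$ for $E>0$. The expansion now follows from Theorem~\ref{formula}(3).

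Finally, $\sigma_f$ is non-zero and symmetric, and it has no atom at $0$ by ergodicity. Hence $S_f\not\equiv0$.
\end{proof}

\begin{example}\label{zeros}
Let $b$ be analytic, non-constant and $C^3$-close to $1$. Put $a=-Ub/(2b)$ and $Q=b^2-a^2-Ua$, so that $Q$ is monotone. The function $\mu=a+ib$ solves $U\mu+\mu^2+Q=0$. It defines a solution $u$ with $|u(t)|^2=b(x)/b(xn_t)$, and $u,\bar u$ are independent. Hence $L(Q)=0$. If $Q$ were constant, then $b(xn_t)$ would be periodic in $t$ with a period independent of $x$, which contradicts mixing. Thus $f=1-Q$ is non-constant, $E_0<1$, and the exponent vanishes at $E=1$.
\end{example}

\subsection*{Arbitrary coupling}
Here no expansion is available, and we argue by rigidity.

\begin{proof}[Proof of Theorem~\ref{main}(2)]
If the zeros of $L$ accumulate inside $(E_0,\infty)$, then $L\equiv0$ there by analyticity. By Proposition~\ref{meromorphic} below, $t\mapsto f(xn_t)$ extends meromorphically to $\C$ for $m$-a.e. $x$. By Proposition~\ref{rigidity}, $f$ is constant, a contradiction.
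\end{proof}

We turn to the two propositions. For a bounded continuous potential $V$, let $u_\pm$ be the solutions that are square integrable at $\pm\infty$, and let $m_\pm(E)=\pm u_\pm'(0)/u_\pm(0)$. The potential is called reflectionless on an interval if $m_+(E+i0)=-\overline{m_-(E+i0)}$ for almost every $E$ in it. This property is invariant under translations of $V$. We use two known facts.

\begin{enumerate}
\item[(a)] (Kotani~\cite{Kotani}.) If the Lyapunov exponent of an ergodic family of potentials vanishes on an interval, then almost every member of the family is reflectionless on it.
\item[(b)] (Marchenko~\cite{Marchenko}, see also~\cite{HMR}.) Let $V$ be reflectionless on $(0,\infty)$. Put $\mm(k)=m_+(k^2)$ for $\im k>0$ and $\mm(k)=-m_-(k^2)$ for $\im k<0$. Then $\mm$ extends holomorphically to $|k|\ge R$, where it satisfies $|\mm(k)-ik|\le C/|k|$. The constants $R$ and $C$ depend only on $\sup|V|$.
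\end{enumerate}

The next proposition is known from the theory of G. Segal and G. Wilson~\cite{SW}, see also~\cite{Johnson}. We include the short proof.

\begin{proposition}\label{meromorphic}
If $L\equiv0$ on $(E_0,\infty)$, then for $m$-a.e. $x$ the function $t\mapsto f(xn_t)$ extends meromorphically to $\C$.
\end{proposition}

\begin{proof}
By (a), we may assume that $V(t)=f(xn_t)-E_0$ is reflectionless on $(0,\infty)$. Let $y_1(t,E)$ and $y_2(t,E)$ solve $-y''+Vy=Ey$, with $(y(0),y'(0))$ equal to $(1,0)$ and $(0,1)$ respectively. Let $\mm_\tau$ be the function in (b) for $V(\cdot+\tau)$. The normalized Weyl solution is
$$y_1(t,k^2)+\mm_0(k)\,y_2(t,k^2)=\exp\int_0^t\mm_\tau(k)\,d\tau .$$
By (b), it equals $e^{ikt}$ times a function holomorphic on $|k|\ge R$ that tends to $1$ at infinity.

Let $H^2$ be the Hardy space of the disc $|k|<R$, and let $P$ be the orthogonal projection onto it from $L^2$ of the boundary circle. For $h\in H^2$ and $t\in\C$ define
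$$Kh(k):=\big(\mm_0(k)-ik\big)\frac{h(k)-h(-k)}{2ik},\qquad T(t)h:=P\big[e^{-ikt}(h+Kh)\big].$$
We have $\norm K\le C/R^2$, so after increasing $R$ the operator $T(0)$ is invertible. Moreover
$$T(t)=e^{-ikt}\,T(0)+Pe^{-ikt}(1-P)K ,$$
where the first term is invertible and the Hankel operator $Pe^{-ikt}(1-P)$ is compact. By the analytic Fredholm theorem, $T(t)^{-1}$ is meromorphic on $\C$.

For real $t$, the entire function $h_t(k)=y_1(t,k^2)+ik\,y_2(t,k^2)$ satisfies $T(t)h_t=1$, by the first paragraph. Therefore $y_1(t,0)=h_t(0)$ extends meromorphically in $t$, and so does $V=y_1''(t,0)/y_1(t,0)$.
\end{proof}

For the second proposition we need three facts from complex analysis.

\begin{enumerate}
\item[(c)] (The cross theorem for meromorphic functions, see~\cite{Kazaryan,JP}.) Let $B\subset\C^n$ be a ball and let $F$ be holomorphic on $B\times\{|t|<\varepsilon\}$. If $F(z,\cdot)$ extends meromorphically to $\C$ for all $z$ in a non-pluripolar set, then $F$ extends meromorphically to $B\times\C$.
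\item[(d)] (Levi, Oka and Docquier-Grauert, see~\cite{DG,KS}.) The domain of existence of a meromorphic germ over a Stein manifold is a Stein manifold.
\item[(e)] (Huckleberry-Margulis~\cite{HM}.) A connected complex semisimple Lie group contains no non-empty closed analytic hypersurface invariant under left translations by a Zariski dense subgroup.
\end{enumerate}

Recall also that subsets of $\R^n$ of positive measure are non-pluripolar in $\C^n$.

\begin{proposition}\label{rigidity}
Let $f$ be real analytic on $M$. If $t\mapsto f(xn_t)$ extends meromorphically to $\C$ for $m$-a.e. $x$, then $f$ is constant.
\end{proposition}

\begin{proof}
Lift $f$ to $G$. At each point of $G$ it defines a holomorphic germ on $\SL_2(\C)$. Let $\Omega$ be the connected component that contains these germs in the space of all meromorphic germs on $\SL_2(\C)$. The projection $\Pi\colon\Omega\to\SL_2(\C)$ is a local biholomorphism, and $\Omega$ is Stein by (d). We regard $G$ as a subset of $\Omega$, where it is non-pluripolar. Our goal is to show that $\Pi$ is a bijection.

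For $p\in\Omega$ and $Z\in\mathfrak{sl}_2(\C)$, let $R(p,Z)\in(0,\infty]$ be the radius of the largest disc centered at $0$ on which $\zeta\mapsto\Pi(p)e^{\zeta Z}$ lifts to $\Omega$, starting at $p$. We denote the lift by $p\,e^{\zeta Z}$. We call $Z$ {\em complete} if $R(\cdot,Z)\equiv\infty$.

\begin{lemma}\label{psh}
The function $-\log R(\cdot,Z)$ is plurisubharmonic on $\Omega$, or identically $-\infty$. In particular, $Z$ is complete if $R(\cdot,Z)=\infty$ on a non-pluripolar set.
\end{lemma}

\begin{proof}
Embed $\Omega$ as a closed submanifold of some $\C^n$, and write $p\,e^{\zeta Z}=\sum_j\phi_j(p)\zeta^j$. By the identity theorem, on its disc of convergence this series takes values in $\Omega$ and is a lift. Hence
$$-\log R(p,Z)=\limsup_{j\to\infty}\tfrac1j\log\norm{\phi_j(p)}.$$
The functions on the right are plurisubharmonic and locally uniformly bounded above. The left side is upper semicontinuous, because the domain of a flow is open. The claim follows.
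\end{proof}

Normalize the norm on $\mathfrak{sl}_2(\C)$ by $\norm Y=1$. Since $M$ is compact, there is $c>0$ such that
\begin{equation}\label{radius}
R(g,Z)\ge c/\norm Z\qquad\text{for all }g\in G\text{ and }Z\ne0 .
\end{equation}
If $W$ is complete, then $p\mapsto p\,e^{tW}$ is an automorphism of $\Omega$ covering a right translation. Therefore
\begin{equation}\label{conjugate}
R(p\,e^{tW},Z)=R(p,\Ad(e^{tW})Z)\qquad\text{for all }t\in\C .
\end{equation}

\smallskip\noindent
{\bf Step 1: $U$ is complete.} Let $F(r,s,t)=f(\bar n_ra_sn_t)$, with $(r,s)$ in a small ball $B\subset\C^2$ centered at $0$. By Fubini's theorem, $F(r,s,\cdot)$ extends meromorphically to $\C$ for almost every real $(r,s)\in B$. By (c), $F$ extends meromorphically to $B\times\C$. As $(r,s,t)\mapsto\bar n_ra_sn_t$ is an open embedding of $B\times\C$, we obtain an open subset of $\Omega$ on which $R(\cdot,U)=\infty$. Now apply Lemma~\ref{psh}.

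\smallskip\noindent
{\bf Step 2: $X$ is complete.} Fix $g\in G$. The function $t\mapsto-\log R(gn_t,Y)$ is subharmonic on $\C$, or identically $-\infty$. By~\eqref{conjugate} and~\eqref{radius} it is at most $C+2\log(1+|t|)$. For real $t$ we have $gn_t\in G$, so there it is at most $-\log c$. The Phragm\'en-Lindel\"of principle in each half-plane gives
$$R(gn_t,Y)\ge c\qquad\text{for all }t\in\C .$$
Thus the point $g\,n_t\,\bar n_\xi\,n_\tau\in\Omega$ is defined for all $t,\tau\in\C$ and $|\xi|<c$, and it depends continuously on these variables. For $\zeta\ne0$ we have the matrix identity
$$\bar n_\zeta\,a_s=n_t\,\bar n_\xi\,n_\tau,\qquad\xi=\zeta e^{s/2},\quad t=\frac{e^{s/2}-1}{\xi},\quad\tau=\frac{e^{-s/2}-1}{\xi},$$
in which $t=\tau=0$ when $s=0$. It shows that
$$R(g\bar n_\zeta,X)\ge2\log(c/|\zeta|)\qquad\text{for }0<|\zeta|<c .$$
Apply the sub-mean value inequality to $\zeta\mapsto-\log R(g\bar n_\zeta,X)$ on circles shrinking to $0$. We get $R(g,X)=\infty$. This holds for every $g\in G$, so $X$ is complete by Lemma~\ref{psh}.

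\smallskip\noindent
{\bf Step 3: $Y$ is complete.} For $g\in G$ and $s\in\R$, by~\eqref{radius} and~\eqref{conjugate},
$$c\le R(ga_s,Y)=R(g,e^{-s}Y)=e^sR(g,Y).$$
Letting $s\to-\infty$ gives $R(g,Y)=\infty$, and Lemma~\ref{psh} applies again.

\smallskip

By these three steps, there is a fixed neighborhood $O$ of the identity such that, for every $p\in\Omega$, the points $p\,\bar n_ra_sn_t$ define a section of $\Pi$ over $\Pi(p)\,O$. So all paths lift and $\Pi$ is a covering. Since $\SL_2(\C)$ is simply connected, $\Pi$ is a bijection.

Hence $f$ extends to a meromorphic function on $\SL_2(\C)$, which is $\Gamma$-invariant by the identity theorem. The lattice $\Gamma$ is Zariski dense, by the Borel density theorem. By (e) the extension has no poles, and none of its level sets is a non-empty hypersurface. Therefore it is constant.
\end{proof}

\section{Uniform estimates and localization}\label{uniform}

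We treat Schr\"odinger operators and strings together. Let $f$ and $\rho>0$ be real analytic on $M$, and consider
$$H(x)=\frac1{\rho(xn_t)}\Big(-\frac{d^2}{dt^2}+f(xn_t)\Big)\qquad\text{on }L^2(\R,\rho(xn_t)\,dt).$$
The eigenvalue equation is~\eqref{ode} with $Q_z=z\rho-f$. Write $L(z)=L(Q_z)$ and $\mu_z=\mu_{Q_z}$. Let $\Ical$ be the open interval of real $E$ for which $Q_E$ is monotone, and fix a compact interval $J\subset\Ical$. Constants may depend on $f$, $\rho$ and $J$. By Theorem~\ref{formula}, for $E\in J$ and $0<\eta\le2$,
\begin{equation}\label{lipschitz}
|L(E+i\eta)-L(E)|\le C\eta .
\end{equation}

\subsection*{Finite scale determinants}
By a theorem of M. Burger~\cite{Burger} (see also~\cite{FF}), there is $\kappa\in(0,1)$ such that for all $x\in M$, $T\ge1$ and Lipschitz $\phi$,
\begin{equation}\label{burger}
\abs{\int_0^T\phi(xn_t)\,dt-T\int_M\phi\,dm}\le C\,T^{1-\kappa}\norm\phi_{\rm Lip}.
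\end{equation}
Here $\norm\phi_{\rm Lip}$ is the sum of the uniform norm and the Lipschitz constant. The theorem is stated there with a Sobolev norm. Smoothing $\phi$ gives~\eqref{burger}, with a smaller exponent.

\begin{lemma}\label{regularity}
For $z=E+i\eta$, with $E\in J$ and $0<\eta\le2$,
$$\eta/C\le\im\mu_z\le|\mu_z|\le C/\eta\qquad\text{and}\qquad\norm{\mu_z}_{\rm Lip}\le C\eta^{-6}.$$
\end{lemma}

\begin{proof}
The map $z\mapsto\mu_z(x)$ is a holomorphic self-map of $\HH$, and $\mu_i(x)$ stays in a compact subset of $\HH$. The first bounds follow from the Schwarz-Pick lemma.

Let $F(t)=\int_t^\infty\rho(xn_\tau)|u_x(\tau)|^2d\tau$. By~\eqref{tail}, $F(0)\le C\eta^{-2}$ and $F\le-C\eta^{-2}F'$. Hence $F(t)\le C\eta^{-2}e^{-c\eta^2t}$ for $t\ge0$, and
$$\int_0^\infty(1+t^2)\,|u_x(t)|^2\,dt\le C\eta^{-6}.$$
Integrating the derivative of the Wronskian of $u_x$ and $u_y$ gives
$$\mu_z(x)-\mu_z(y)=\int_0^\infty\big(Q_z(xn_t)-Q_z(yn_t)\big)\,u_x(t)\,u_y(t)\,dt .$$
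Since $\dist(xn_t,yn_t)\le C(1+t^2)\dist(x,y)$, the Cauchy-Schwarz inequality finishes the proof.
\end{proof}

For $I=[a,b]$, let $D_I(x,z)=\varphi(b)$, where $\varphi$ is the solution with $\varphi(a)=0$ and $\varphi'(a)=1$. This is an entire function of $z$ of order $1/2$. Its zeros are simple, and they form the Dirichlet spectrum $\Sigma_I(x)\subset\R$ of $H(x)$ on $I$. The next estimate has no exceptional phases. It is derived from the distribution of the eigenvalues, in the spirit of~\cite{JK}.

\begin{proposition}\label{determinant}
Let $\beta=\kappa/7$. For all $x\in M$, $E\in J$ and intervals $I$ of length $T\ge1$, with $d=\dist(E,\Sigma_I(x))$,
$$-C\,T^{1-\beta}\Big(1+\log^+\frac1d\Big)\le\log|D_I(x,E)|-T\,L(E)\le C\,T^{1-\beta}.$$
\end{proposition}

\begin{proof}
We may assume that $I=[0,T]$, and we write $D(z)=D_I(x,z)$. Let $\eta=T^{-\beta}$ and let $z$ be $E+i\eta$ or $E+2i\eta$. The Wronskian $\varphi'u_x-\varphi u_x'$ equals $1$, so
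\begin{equation}\label{wronskian}
D(z)\,u_x(T)\,\Big(\frac{\varphi'(T)}{\varphi(T)}-\mu_z(xn_T)\Big)=1 .
\end{equation}
By~\eqref{flux}, $-\varphi'(T)/\varphi(T)$ is a holomorphic self-map of $\HH$ as a function of the spectral parameter. Its value at $i$ lies in a fixed compact subset of $\HH$, by the time reversal of the first step in the proof of Proposition~\ref{weyl}. As in Lemma~\ref{regularity}, the last factor in~\eqref{wronskian} therefore has modulus between $\eta/C$ and $C/\eta$.

By~\eqref{riccati}, $\log|u_x(T)|=\re\int_0^T\mu_z(xn_t)\,dt$. Note that $\eta^{-6}T^{1-\kappa}=T\eta$. Using~\eqref{burger}, Lemma~\ref{regularity}, Proposition~\ref{exponent} and~\eqref{lipschitz}, we obtain
\begin{equation}\label{complex det}
\log|D(z)|=T\,L(E)+O(T\eta).
\end{equation}

Let $d_j$ be the distances from $E$ to the zeros of $D$. By Hadamard's factorization and~\eqref{complex det},
\begin{align*}
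2\log\abs{\frac{D(E+i\eta)}{D(E)}}&=\sum_j\log\Big(1+\frac{\eta^2}{d_j^2}\Big),\\
2\log\abs{\frac{D(E+2i\eta)}{D(E+i\eta)}}&=\sum_j\log\Big(1+\frac{3\eta^2}{d_j^2+\eta^2}\Big)\le C\,T\eta .
\end{align*}
If $d_j\ge\eta$, the $j$-th term of the first sum is at most that of the second. If $d_j<\eta$, the former is at most $\log2+2\log^+(1/d)$ and the latter is at least $\log(5/2)$. So the first sum lies between $0$ and $C\,T\eta\,(1+\log^+(1/d))$. Together with~\eqref{complex det}, this proves both bounds.
\end{proof}

\subsection*{Double resonances}
We move $x$ in the direction $Y$, and we let the endpoints of the intervals follow the resulting change of time.

\begin{lemma}\label{velocity}
Let $x_r=x\bar n_r$, and let $I_r=[a(r),b(r)]$ with $\dot a=a^2$ and $\dot b=b^2$. Let $E=E(r)$ be the $j$-th point of $\Sigma_{I_r}(x_r)$, and let $\psi$ be a corresponding real normalized eigenfunction. Then
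$$\dot E=-\int_a^b\Big(2t\,(2Q_E-XQ_E)(x_rn_t)+YQ_E(x_rn_t)\Big)\,\psi(t)^2\,dt .$$
\end{lemma}

\begin{proof}
Freeze $E$ and put $q(r,t)=Q_E(x_rn_t)$. The first variation formula for a simple Dirichlet eigenvalue gives
$$\dot E=-\int_a^b\partial_rq\;\psi^2\,dt-\big[t^2\psi'^2\big]_a^b .$$
By~\eqref{commutation}, $\partial_rq=YQ_E-2t\,XQ_E-t^2\partial_tq$. From $\psi''+q\psi=0$ and the boundary conditions we get $(\psi'^2+q\psi^2)'=\partial_tq\,\psi^2$ and $\int_a^bt\,\psi'^2=\int_a^bt\,q\,\psi^2$. Hence
$$\big[t^2\psi'^2\big]_a^b=\int_a^b\big(t^2(\psi'^2+q\psi^2)\big)'\,dt=\int_a^b(4t\,q+t^2\partial_tq)\,\psi^2\,dt .$$
The terms with $\partial_tq$ cancel, and the formula follows.
\end{proof}

Given an integer $\ell$, we say that $E$ is {\em resonant} for $I$ at $x$ if $\dist(E,\Sigma_I(x))\le\ell^{-13}$.

\begin{proposition}\label{resonances}
For every large $\ell$ there are intervals $I_\ell^0$, $I_\ell^+$ and $I_\ell^-$, with endpoints within distance $1$ of those of $[-\ell,\ell]$, $[\ell^2,\ell^3]$ and $[-\ell^3,-\ell^2]$ respectively, such that the following holds. For $x$ outside a set of measure at most $C\ell^{-2}$, no $E\in J$ is resonant both for $I^0_\ell$ and for one of $I_\ell^\pm$.
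\end{proposition}

\begin{proof}
Describe the three intervals by the vector $\tau\in\R^6$ of their endpoints. Let $P_1\subset P_2$ be the cubes of sides $1$ and $2$ centered at the vector of reference endpoints. Let $\Rcal$ be the set of pairs $(x,\tau)$ for which some $E\in J$ is resonant for the central interval and for one of the outer ones. By Fubini's theorem it suffices to show that $\vol(\Rcal\cap(M\times P_1))\le C\ell^{-2}$.

Consider the flow
$$\Phi_r(x,\tau)=\Big(x\bar n_r,\Big(\frac{\tau_i}{1-r\tau_i}\Big)_{i=1}^6\Big),\qquad|r|\le\delta:=\ell^{-7},$$
along which $\dot\tau_i=\tau_i^2$. For large $\ell$ and $\tau\in P_2$, it moves each endpoint by less than $1/2$, and its Jacobian is at most $2$. Changing variables and averaging in $r$, we get
\begin{equation}\label{average}
\vol\big(\Rcal\cap(M\times P_1)\big)\le\frac2\delta\int_{M\times P_2}\big|\{r\in[0,\delta]\colon\Phi_r(y)\in\Rcal\}\big|\,dy .
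\end{equation}

Fix $y\in M\times P_2$, and a compact interval $J'\subset\Ical$ with $J$ in its interior. On $M\times J'$ the function $(2Q_E-XQ_E)/\rho$ lies between two positive constants. Let $E(r)$ and $E'(r)$ be eigenvalues, with fixed indices, of the central interval and of an outer one. As long as they are in $J'$, Lemma~\ref{velocity} gives
$$|\dot E|\le C\ell,\qquad c\,\ell^2\le|\dot E'|\le C\ell^3 .$$
Suppose that for some $r\in[0,\delta]$ both are within $\ell^{-13}$ of a point of $J$. Since $\ell^3\delta\to0$, they remain in $J'$ on all of $[0,\delta]$. There $E-E'$ is monotone with speed at least $1$. So $|E-E'|\le2\ell^{-13}$ only on a set of length at most $4\ell^{-13}$.

By Sturm comparison, an eigenvalue in $J'$ of an interval $I$ has index at most $C|I|$. Thus at most $C\ell^4$ pairs of indices are involved, and~\eqref{average} is bounded by $C\ell^{7}\ell^4\ell^{-13}=C\ell^{-2}$.
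\end{proof}

\subsection*{Decay of the eigenfunctions}
We can now prove the main result of this section. Let $P_J$ denote the spectral projection of $H(x)$ on $J$.

\begin{theorem}\label{localization}
Assume that $\gamma:=\min_JL>0$. Then for $m$-a.e. $x$ the spectrum of $H(x)$ in $J$ is pure point, and the corresponding eigenfunctions satisfy~\eqref{decay}. Moreover, for every compactly supported $\phi\in L^2(\R)$,
$$\sup_{s\in\R}\big|\big(e^{-isH(x)}P_J\,\phi\big)(t)\big|\le C(x,\phi)\,e^{-c|t|^{1/3}}.$$
\end{theorem}

\begin{proof}
By the Borel-Cantelli lemma, for $m$-a.e. $x$ the conclusion of Proposition~\ref{resonances} holds for all large $\ell$. Fix such an $x$.

Let $I=[a,b]$ be one of the three intervals at scale $\ell$, and let $E\in J$ be non-resonant for it. Every solution $\psi$ at energy $E$ satisfies
$$\psi(t)=\frac{\psi(a)\,D_{[t,b]}(x,E)+\psi(b)\,D_{[a,t]}(x,E)}{D_I(x,E)},\qquad t\in I .$$
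The determinants of intervals shorter than $1$ are bounded. So Proposition~\ref{determinant} gives
\begin{equation}\label{poisson}
|\psi(t)|\le\exp\Big(C|I|^{1-\beta}\log\ell-L(E)\dist(t,\partial I)\Big)\big(|\psi(a)|+|\psi(b)|\big).
\end{equation}

For spectrally almost every $E$ there is a polynomially bounded solution $\psi\not\equiv0$, see~\cite{Simon}. (For $\rho\not\equiv1$ one first applies the Liouville transformation.) Take such a pair with $E\in J$. If $E$ were non-resonant for $I^0_\ell$ for infinitely many $\ell$, then~\eqref{poisson} would force $\psi\equiv0$. Hence, for all large $\ell$, the energy $E$ is resonant for $I_\ell^0$ and non-resonant for both $I_\ell^\pm$.

Given a large $|t|$, choose $\ell$ with $\ell^3/4\le|t|\le\ell^3/2$. Then $t$ lies in one of $I_\ell^\pm$, at distance at least $|t|-\ell^2-1$ from its boundary. Now~\eqref{poisson} yields~\eqref{decay}. In particular $\psi\in L^2$, so the spectrum in $J$ is pure point. Eigenfunctions are bounded, so~\eqref{decay} holds for all of them.

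Let $\{\psi_j\}$ be an orthonormal basis of eigenfunctions of the range of $P_J$. On this range the $H^1$ norm is controlled by the $L^2$ norm. So point evaluations are uniformly bounded on it, and $\sum_j|\psi_j(t)|^2\le C$ for all $t$. Let $t'$ be in the support of $\phi$, and let $t$ and $\ell$ be as above. Each eigenvalue is non-resonant either for $I_\ell^0$ or for both $I_\ell^\pm$. By~\eqref{poisson}, one of $|\psi_j(t')|$ and $|\psi_j(t)|$ is then at most $e^{-\gamma\ell/2}\sum_a|\psi_j(a)|$, where $a$ runs over the six endpoints. The Cauchy-Schwarz inequality gives
$$\sum_j|\psi_j(t)\,\psi_j(t')|\le Ce^{-\gamma\ell/2}.$$
Expanding $P_J\phi$ in this basis proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3) and of Theorem~\ref{string}]
A fixed energy $E$ is almost surely not an eigenvalue. Indeed, put $F(x)=\rho(x)|\psi(0)|^2$ if $H(x)$ has a normalized eigenfunction $\psi$ at $E$, and $F(x)=0$ otherwise. This is well defined because eigenvalues are simple. The integral $\int_\R F(xn_t)\,dt$ equals $1$ in the first case and $0$ in the second. Its mean over $M$ is $0$ or $\infty$ by the invariance of $m$, so it is $0$.

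Suppose that the zeros of $L$ in $\Ical$ are isolated. They are then countable, and almost surely carry no spectral measure. The rest of $\Ical$ is a countable union of compact intervals to which Theorem~\ref{localization} applies. Hence, almost surely, the spectrum in $\Ical$ is pure point and~\eqref{decay} holds there. For $\rho\equiv1$ we have $\Ical=(E_0,\infty)$, so item (3) of Theorem~\ref{main} follows from item (2).

For the string we take $f=0$ and $\rho=1+\lambda g$. If $\lambda$ is small then $2\rho-X\rho>0$, so $\Ical=(0,\infty)$. Choose $E_1>0$ with $S_g(2\sqrt{E_1})>0$. By Theorem~\ref{weak}, the cocycle $Q_{E_1}=E_1+\lambda E_1g$ has a positive exponent for all small $\lambda\ne0$. Since $L$ is analytic on $\Ical$, its zeros there are isolated, and the previous paragraph applies. Finally, the operator is non-negative and $0$ is not an eigenvalue, so $\Ical$ carries the whole spectral measure.
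\end{proof}

\end{document}
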